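\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb R^4_+}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Blow-up rates for a critical Neumann problem]{Existence and classification of finite time bubbling rates for the heat equation with a critical Neumann condition on $\mathbb R^4_+$}
\author{Claude}
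\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the energy critical problem
$$u_t=\Delta u\ \text{ in }\HH\times(0,T),\qquad -\pp_{x_4}u=u^2\ \text{ on }\R^3\times(0,T).$$
Given any $T>0$, distinct points $q_1,\dots,q_k\in\R^3$ and positive integers $l_1,\dots,l_k$, we construct a solution which concentrates one bubble at each $q_j$, at the scale
$$\mu_j(t)=(\beta_j+o(1))\,(T-t)^{l_j}\,|\log(T-t)|^{-\frac{2l_j}{2l_j-1}},\qquad \beta_j>0 .$$
Conversely, every finite energy solution which blows up in finite time by concentrating a single bubble has one of these rates. No symmetry is assumed, and the remainder need not be small.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with finite time singularities of
\begin{equation}\label{eq}
\begin{cases}
u_t=\Delta u&\text{in }\HH\times(0,T),\\
-\pp_{x_4}u=u^2&\text{on }\R^3\times(0,T).
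\end{cases}
\end{equation}
This is the extension form of $(\pp_t-\Delta)^{1/2}u=u^2$ in $\R^3$, see \cite{ST}. The scaling $u\mapsto ru(rx,r^2t)$ preserves both \eqref{eq} and the energy $\frac12\int_{\HH}|\nabla u|^2-\frac13\int_{\R^3}u^3$. A bounded initial datum $u_0$ generates a unique solution, smooth for $t>0$, which continues as long as it is bounded. The bubbles
$$U_{\mu,\xi}(x)=\frac{2\mu}{|\tilde x-\xi|^2+(x_4+\mu)^2},\qquad x=(\tilde x,x_4),\quad \mu>0,\quad \xi\in\R^3,$$
are steady states. For integers $l\ge1$ put
$$\varrho_l(t)=(T-t)^l\,|\log(T-t)|^{-\frac{2l}{2l-1}}.$$

Fang, Wei and Zheng \cite{FWZ} constructed, for small $T$, solutions of \eqref{eq} which concentrate bubbles at prescribed points, all at the rate $\varrho_1$. We obtain every rate $\varrho_l$, in any combination and for any $T$.

\begin{theorem}\label{thm1}
Let $T>0$, let $q_1,\dots,q_k\in\R^3$ be distinct, and let $l_1,\dots,l_k$ be positive integers. There is $u_0\in C_c^\infty(\overline{\HH})$ whose solution exists on $[0,T)$, blows up exactly at $q_1,\dots,q_k$, and satisfies
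$$u(\cdot,t)-\sum_{j=1}^kU_{\mu_j(t),\xi_j(t)}\to u^*\quad\text{in }L^\infty\cap\dot H^1\quad\text{as }t\nearrow T.$$
Here $u^*$ is continuous, $u^*(q_j)=0$, $\xi_j(t)\to q_j$, and
$$\mu_j(t)=(\beta_j+o(1))\varrho_{l_j}(t),\qquad\beta_j>0.$$
If $Z_0^*\in C_c^\infty(\overline{\HH})$ is given, with no sign condition, and $T$ is small, we can also arrange that $|u-Z_0^*|\le C\sqrt T$ at distance at least $T^{1/4}$ from the points $q_j$.
\end{theorem}

The main result says that, for one bubble, this list of rates is complete.

\begin{theorem}\label{thm2}
Let $u$ solve \eqref{eq} with $u_0\in L^\infty\cap\dot H^1$ and $T<\infty$. Suppose there are $\mu(t)\to0$ and $\xi(t)\in\R^3$ such that, as $t\nearrow T$, the difference $u(\cdot,t)-U_{\mu(t),\xi(t)}$ either converges in $\dot H^1$ or stays bounded in $L^\infty$. Then $\xi(t)$ has a limit $q$, and there are an integer $l\ge1$ and $\beta>0$ such that
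$$\mu(t)=(\beta+o(1))\varrho_l(t).$$
After a change of $(\mu,\xi)$ by $o(\mu)$, the difference converges in $L^\infty\cap\dot H^1$ to a continuous function vanishing at $q$.
\end{theorem}

By Theorem \ref{thm1} and scaling, every pair $(l,\beta)$ occurs for some $T$.

Both theorems rest on a local result. Write
$$[\phi]_{x,r}=\|\phi\|_{L^4(B_r(x)\cap\HH)}+\|\phi\|_{L^3(B_r(x)\cap\R^3)}.$$
We call $(q,T)$ a \emph{simple bubbling point} if there are $\mu(t)\to0$ and $\xi(t)\to q$ with
\begin{equation}\label{simple}
\lim_{r\to0}\limsup_{t\nearrow T}\,[u(\cdot,t)-U_{\mu(t),\xi(t)}]_{q,r}=0 .
\end{equation}

\begin{theorem}\label{thm3}
Let $u$ be a smooth solution of \eqref{eq} for $|x-q|<R$, $T-R^2<t<T$, and let $(q,T)$ be a simple bubbling point. After a change of $(\mu,\xi)$ by $o(\mu)$,
$$u(x,t)-U_{\mu(t),\xi(t)}(x)\to0\quad\text{as }(x,t)\to(q,T).$$
Either $\mu(t)=(\beta+o(1))\varrho_l(t)$ for some $l\ge1$ and $\beta>0$, or $\mu$ is \emph{flat}, that is, $\mu(t)=O((T-t)^b)$ for every $b$. In both cases $u$ takes negative values in every neighbourhood of $(q,T)$.
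\end{theorem}

Our exclusion of flat rates uses that $q$ is the only singular point. We do not exclude a flat rate at one of several simultaneous blow-up points, and we do not consider several bubbles at the same point.

\begin{remark}
The main theorem of \cite{FWZ} also states that $\|u-\sum_jU_{\mu_j,\xi_j}-Z_0^*\|_{L^\infty}\le T^c$, for a fixed $Z_0^*$ with $Z^*_0(q_j)<0$. By Theorem \ref{thm3} this norm is at least $|Z_0^*(q_j)|$. Indeed, the nonlocal correction used in \cite{FWZ} is of order one near $q_j$. This is why we compare $u$ with $Z_0^*$ only away from the points $q_j$. No result of \cite{FWZ} is used below.
\end{remark}

The rates $\varrho_l$ were found formally by Filippas, Herrero and Vel\'azquez \cite{FHV} for $u_t=\Delta u+u^3$ in $\R^4$. For that equation, the case $l=1$ was constructed by Schweyer \cite{S} and, at several points, by del Pino, Musso, Wei and Zhou \cite{DMWZ}. Li, Sun and Wang \cite{LSW} treated $l=2$, and the preprint \cite{Z} treats general $l$ at one point. Rapha\"el and Schweyer \cite{RS} obtained the same rates for the corotational harmonic map flow; see \cite{DDW} for $l=1$ without symmetry. For the critical boundary condition on $\R^5_+$, where the rates are pure powers, Wei, Ye, Zeng and Zhang \cite{WYZZ} constructed different rates at different points for small $T$. As in \cite{ZZ,WYZZ}, we select the rates by adjusting Taylor coefficients of a solution of the heat equation.

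Much less is known about classification. Mizoguchi \cite{M} classified radial type II rates for large supercritical powers. For the critical Fujita equation in dimensions $n\ge7$ there are rigidity results by Collot, Merle and Rapha\"el \cite{CMR}, Wang and Wei \cite{WW}, and Kim and Merle \cite{KM}. In dimensions $3,4,5$, T.~Kim \cite{K} recently proved that radial $\dot H^1$-bounded solutions have at most one bubble, and he records the law of its scale as an open problem. We know of no earlier classification for \eqref{eq}.

Here is the idea of the proof. A local energy estimate, in the spirit of \cite{CMR}, shows that on a cylinder of size $r\gg\mu$ the remainder is close to a solution $h_r$ of the heat equation, and that $\dot\mu\log(r/\mu)\approx h_r(q,t)$. If $h_r(q,t)\approx A(r)(t-T)^{l-1}$, then the slowly decaying tail of $\pp_tU_{\mu,\xi}$ forces
$$\frac{dA}{d\log(1/r)}\approx-\frac{A}{\log(r/\mu)}\approx-\frac{A}{(2l-1)\log(1/r)},$$
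and this gives $\varrho_l$. We justify these relations by a Campanato iteration, combined with an argument of Levinson type for the Taylor coefficients of $h_r$. To rule out flat rates we use that the bubble is a \emph{positive} source. Its emissions contribute with a common sign to each high time derivative of the regular part of $u$ at $(q,T)$. For a flat rate these derivatives vanish, and this is incompatible with analyticity in time.

Section \ref{s2} collects facts about the bubble. Sections \ref{s3} and \ref{s4} treat the inner and the outer estimates. Theorems \ref{thm3}, \ref{thm2} and \ref{thm1} are proved in Sections \ref{s5}, \ref{s6} and \ref{s7}, in this order.

\medskip
{\bf Notations:}
\begin{enumerate}
\item $f\lesssim g$ means $f\le Cg$, and $f\asymp g$ means $f\lesssim g\lesssim f$. The number $\delta_0>0$ is a small absolute constant.
\item We identify $\R^3$ with $\pp\HH$ and put $\pp_\nu=-\pp_{x_4}$, $B_r^+=B_r\cap\HH$, $B_r'=B_r\cap\R^3$. The symbols $\int_\pp$ and $\|\cdot\|_{s,\pp}$ refer to the boundary, and $\Delta'$ is the Laplacian of $\R^3$. Cut-off functions centered on the boundary are radial, so $\pp_\nu\chi=0$.
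\item Functions on $\HH$ are extended evenly in $x_4$. The condition $\pp_\nu u=g$ then becomes a source $2g\delta_\pp$, where $\delta_\pp$ is surface measure on $\R^3$. The heat kernel of $\R^4$ is $G$, and $G*$ is convolution in space and time.
\item \emph{Caloric} means solving the heat equation. Degrees are parabolic, so $t$ has degree two. We denote by $R_j$ the radial caloric polynomial with $R_j(0,t)=t^j$.
\end{enumerate}

\section{The bubble and the linearized operator}\label{s2}

Write $p=(\mu,\xi)$ and $X=x-\xi+\mu e_4$, so that $U_p=2\mu|X|^{-2}$. The functions $W_0=\pp_\mu U_p$ and $W_i=\pp_{\xi_i}U_p$, $i=1,2,3$, are harmonic and satisfy $\pp_\nu W_i=2U_pW_i$. Moreover
\begin{equation}\label{W}
\big|W_0-2|X|^{-2}\big|+\sum_{i=1}^3|W_i|\lesssim\mu|X|^{-3},\qquad\sum_{i=0}^3|\pp_pW_i|\lesssim|X|^{-3}.
\end{equation}
Consider the quadratic form
$$\mathcal B_p(\phi)=\int_{\HH}|\nabla\phi|^2-2\int_\pp U_p\phi^2 .$$
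A conformal map onto the unit ball turns the problem $\Delta\phi=0$, $\pp_\nu\phi=cU_p\phi$ into the Steklov problem, with eigenvalues $c=1,2,3,\dots$. Hence $\mathcal B_p$ has index one on $\dot H^1$, and its kernel is spanned by $W_0,\dots,W_3$; see also \cite{DDS}.

Take $p=(1,0)$ for the moment. Fix $Y\in C_c^\infty(\overline{\HH})$ with $\mathcal B_p(Y)=-1$ and $\pp_\nu Y=2U_pY$. To find it, truncate $U_p$, correct the normal derivative in a thin layer, and normalize. Put $\cZ_4=\Delta Y$. Choose $\cZ_0,\dots,\cZ_3\in C_c^\infty(\HH)$ with $\int\cZ_iW_j=\delta_{ij}$ and $\int\cZ_iY=0$. Let all these functions be supported in $B_{R_*}$. For general $p$ put
$$Y_p=\frac1\mu Y\Big(\frac{x-\xi}\mu\Big),\qquad\ell_i(\phi)=\frac1{\mu^{3}}\int_{\HH}\phi(x)\,\cZ_i\Big(\frac{x-\xi}\mu\Big)dx .$$
Then $\ell_4(\phi)=-\mathcal B_p(\phi,Y_p)$. In particular $\ell_4(Y_p)=1$ and $\ell_4(W_j)=0$.

\begin{lemma}
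For $\phi\in C^2_c(\overline{\HH})$, uniformly in $p$,
\begin{align}
c\|\nabla\phi\|_2^2&\le\mathcal B_p(\phi)+C\sum_{i=0}^4\ell_i(\phi)^2,\label{coer}\\
\|\phi\|_{12,\pp}+\|\phi\|_{16}&\lesssim\|\Delta\phi\|_{16/9}+\|\pp_\nu\phi-2U_p\phi\|_{12/5,\pp}+\mu^{-3/4}\sum_{i=0}^3|\ell_i(\phi)|.\label{ell}
\end{align}
\end{lemma}

\begin{proof}
By scaling, let $p=(1,0)$. The form is nonnegative on $\ker\ell_4$, where it vanishes only on the span of the $W_i$, and its boundary term is compact. This gives \eqref{coer}.

Let $\mathcal Kg$ be the decaying harmonic function with normal derivative $g$. We use the Hardy--Littlewood--Sobolev and trace inequalities, and the bound $L^{12}(\R^3)\to L^{16}(\HH)$ for harmonic extension \cite{HWY}. They show that both norms of $\phi-\mathcal K(2U_p\phi)$ are controlled by the first two terms on the right of \eqref{ell}. Since $U_p\in L^3(\R^3)$, the map $\phi\mapsto\mathcal K(2U_p\phi)$ is compact on $L^{12}(\R^3)$. A fixed point has $U_p\phi\in L^{3/2}(\R^3)$, so it belongs to $\dot H^1$ and is a combination of the $W_i$. Now \eqref{ell} follows from Fredholm theory.
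\end{proof}

Suppose a solution is close to a bubble in the norm $[\,\cdot\,]$, on a ball much larger than the scale of the bubble. The implicit function theorem gives locally unique parameters $p(t)$, smooth in $t$, with
\begin{equation}\label{dec}
u=U_{p(t)}+\eps,\qquad\ell_i(\eps)=0\quad(i=0,\dots,3).
\end{equation}
They differ from the original ones by $O(\mu\sum_{i\le3}|\ell_i|)$, the $\ell_i$ being evaluated on the original remainder. We put $a(t)=\ell_4(\eps)$. Differentiating $\ell_i(\eps)$ and using $u_t=\Delta\eps$, we get
\begin{equation}\label{mod}
|\dot p|+\mu|\dot a|\lesssim\|u_t\|_{L^2(B^+_{R_*\mu}(\xi))},\qquad|\dot p|\lesssim\sup_{B^+_{R_*\mu}(\xi)}|\eps| .
\end{equation}

We also need the usual $\eps$-regularity lemma.

\begin{lemma}\label{ereg}
Let $\phi_t=\Delta\phi+f$ and $\pp_\nu\phi=(V+\phi)\phi$ in $B_1^+(x_1)\times(-1,0]$, where $x_1\in\overline{\HH}$. Assume
$$\sup_t\|\phi\|_{3,\pp}\le\delta_0,\qquad|V|\le K,\qquad D:=\|\phi\|_{L^2}+\|f\|_{L^2_tL^\infty_x}\le K.$$
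Then $|\phi|\le C_KD$ in $B^+_{1/2}(x_1)\times[-\frac14,0]$.
\end{lemma}

\begin{proof}
Test with $\zeta^2|\phi|^{s-2}\phi$, where $\zeta$ is a cut-off and $2\le s\le6$. The nonlinear term is at most $\delta_0\|\zeta|\phi|^{s/2}\|_{3,\pp}^2$, and the trace inequality absorbs it. Finitely many Moser steps bound $\phi$ in $L^6_tL^9(\R^3)$ locally. Since $\frac26+\frac39<1$, the boundary potential $V+\phi$ is subcritical, and the linear Moser iteration concludes the proof.
\end{proof}

\section{Estimates for the inner problem}\label{s3}

Let $J=[S_0,S]\subset[-1,1]$ meet $[-\frac14,\frac14]$. Let $u$ be a solution in $B_1^+\times J$, smooth for $t>S_0$, with $u\in C(J;H^1)$ and $u_t\in L^2$. Assume \eqref{dec} and
$$[\eps(t)]_{0,1}\le\delta_0,\qquad\mu+|\xi|\le\lambda\le\delta_0\qquad(t\in J).$$
Let $P$ be another solution of \eqref{eq}, possibly zero, with $|P|+|P_t|\le\varpi|x|$ and $\varpi\le\delta_0$. Put $U=U_{p(t)}$, $w=\eps-P$ and $\kappa=\varpi\lambda\log(1/\lambda)$. Then
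\begin{equation}\label{weq}
v:=\Delta w=w_t+U_t,\qquad\pp_\nu w=2Uw+(2P+w)w+2UP .
\end{equation}
With $J_\rho=J\cap[-\rho^2,\rho^2]$, and with spatial norms over $B_\rho^+$ or $B'_\rho$, define
$$\cN(\rho)^2=\sup_{J_\rho}\|w\|_{H^1}^2+\int_{J_\rho}\Big(\|v\|_2^2+|\dot p|^2+\|w\|_{12,\pp}^2+\|w\|_{16}^2\Big)dt .$$

\begin{lemma}\label{cacc}
We have
$$\cN(3/4)\lesssim\|w\|_{L^1(B_1^+\times J)}+\kappa+D_0+D_1,$$
where $D_0=\|w(S_0)\|_{H^1(B_1^+)}$ and $D_1=|a(S)|$. The term $D_0$ can be omitted if $S_0=-1$, and $D_1$ can be omitted if $S=1$. If $P=0$ and $w(S_0)$ is a multiple of $Y_p$, one may take $D_0=\|w(S_0)\|_{L^1}$. The estimate also holds without a bubble, that is, for $w=u$ with $U,P,a,\dot p$ replaced by zero.
\end{lemma}

\begin{proof}
Let $\frac34\le\rho<\rho'\le1$, and let $K$ denote constants of the form $C(\rho'-\rho)^{-C}$. Take a cut-off $\chi$ equal to one on $B_\rho$ and supported in $B_{\rho'}$. Norms are taken over $B^+_{\rho'}$. Since $|x|\le|X|+|\xi|$,
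$$\|UP\|_{12/5,\pp}+\mu^{-1}\sum_{i=0}^4|\ell_i(P)|+\int_\pp|X|^{-2}U|P|\lesssim\kappa ,$$
and the same holds for $P_t$. By \eqref{mod},
\begin{equation}\label{pdot}
|\dot p|+\mu|\dot a|\lesssim\|\chi v\|_2+\kappa .
\end{equation}

\emph{Step 1. Estimates at a fixed time.} Apply \eqref{ell} to $\chi w$. The term $(2P+w)\chi w$ is absorbed, because $\|2P+w\|_{3,\pp}\lesssim\delta_0$. Thus
\begin{equation}\label{e1}
\|\chi w\|_{12,\pp}+\|\chi w\|_{16}\lesssim\|\chi v\|_2+K\|w\|_{H^1}+\kappa .
\end{equation}
Testing \eqref{weq} against $Y_p$ gives
\begin{equation}\label{e2}
|a|\lesssim\mu\|\chi v\|_2+\delta_0\|\nabla(\chi w)\|_2+\kappa .
\end{equation}
Also $|a|\lesssim\mu^{-1}\|w\|_2+\kappa$, so that $a^2\lesssim\|w\|_2\|v\|_2+\delta_0^2\|\nabla(\chi w)\|_2^2+\kappa^2$. We test \eqref{weq} against $\chi^2w$ and use \eqref{coer} to obtain
\begin{equation}\label{e3}
\|\nabla(\chi w)\|_2^2\lesssim\|w\|_2\|v\|_2+K\|w\|_2^2+\kappa^2 .
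\end{equation}

\emph{Step 2. The energy.} Let
$$\mathcal E=\frac12\int\chi^2|\nabla w|^2-\int_\pp\chi^2\Big((U+P)w^2+\frac13w^3+2UPw\Big).$$
By \eqref{coer},
\begin{equation}\label{e4}
c\|\nabla(\chi w)\|_2^2-K\|w\|_2^2-C(a^2+\kappa^2)\le\mathcal E\lesssim\|w\|_{H^1}^2+\kappa^2 .
\end{equation}
Differentiate $\mathcal E$, substitute $w_t=v-U_t$, and apply Green's formula to $\int\chi^2U_t\Delta w$. Since $\pp_\nu U_t=2UU_t$, the boundary terms $U_tw^2$ and $2U_tPw$ cancel, and
$$\dot{\mathcal E}+\|\chi v\|_2^2=-2\int\chi w_t\nabla\chi\cdot\nabla w+\int w\,\Delta(\chi^2U_t)+\int_\pp\chi^2\big(2UPU_t-P_tw^2-2UP_tw\big).$$
The function $U_t$ is harmonic, and it is $O(|\dot p|)$ with its gradient on the support of $\nabla\chi$. Hence \eqref{pdot} gives
\begin{equation}\label{e5}
\dot{\mathcal E}+\tfrac12\|\chi v\|_2^2\le K\|w\|_{H^1}^2+C\kappa^2 .
\end{equation}

Let $\theta(t)$ be a cut-off equal to one for $|t|\le\rho^2$ and zero for $|t|\ge\rho'^2$. Put
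$$\Sigma=K\Big(\int_{J_{\rho'}}\|w\|_{H^1}^2+\sup_{J_{\rho'}}\|w\|_2^2+\kappa^2+D_0^2+D_1^2\Big).$$
Multiply \eqref{e5} by $\theta$, integrate, and use \eqref{e4} at the endpoints. This bounds $\int\theta\|\chi v\|_2^2$ and $\sup\theta\mathcal E$ by $\Sigma$. If $P=0$ and $w(S_0)=\alpha Y_p$, then $\mathcal E(S_0)=-\alpha^2/2+O(|\alpha|^3)\le0$, so no initial term is needed here.

Let $a_0=C(\delta_0\cN(\rho')+\kappa)$. By \eqref{e2} we have $(|a|-a_0)_+\lesssim\mu\|\chi v\|_2$ on $J_{\rho'}$. With \eqref{pdot} this gives
$$\Big|\frac d{dt}(|a|-a_0)_+^2\Big|\lesssim\|\chi v\|_2^2+\kappa^2 .$$
Multiplying by $\theta$ and integrating backward from $S$, we get $\sup_{J_\rho}a^2\lesssim a_0^2+\Sigma$. By \eqref{pdot}, \eqref{e1} and \eqref{e4},
\begin{equation}\label{e6}
\cN(\rho)^2\lesssim\delta_0^2\cN(\rho')^2+\Sigma .
\end{equation}

\emph{Step 3. Interpolation.} We have $\|w_t\|_1\lesssim\|v\|_2+|\dot p|$. So $t\mapsto w(t)\in L^1$ is $\frac12$-H\"older on $J_{\rho'}$, with constant $C\cN(\rho')$. Average over a short time interval, or go back to $S_0$, and then interpolate $L^2$ between $L^1$ and $H^1$. For every $\eta\in(0,1)$ this gives
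$$\sup_{J_{\rho'}}\|w\|_2\le\eta\cN(\rho')+C\eta^{-C}\big(\|w\|_{L^1(B_1^+\times J)}+D_0\big).$$
Use \eqref{e6} for the radii $\rho,\frac{\rho+\rho'}2$, and \eqref{e3} for the radii $\frac{\rho+\rho'}2,\rho'$. With a suitable $\eta$ we find
$$\cN(\rho)\le\tfrac12\cN(\rho')+K\big(\|w\|_{L^1(B_1^+\times J)}+\kappa+D_0+D_1\big).$$
The standard iteration lemma \cite[Lemma 6.1]{Gi} removes the first term on the right. Without a bubble the same proof applies, with the corresponding terms absent.
\end{proof}

Next we derive the equation for $\mu$. Let $W_\infty=2|x|^{-2}$, and fix a cut-off $\chi$ equal to one on $B_{1/16}$ and supported in $B_{1/8}$. For $t'<t$ define
$$\mathcal I[\phi]=\frac1{4\pi^2}\bigg(\int_{t'}^t\int_{\HH\setminus B_{1/16}}\phi\,\Delta(\chi W_\infty)-\Big[\int_{\HH}\chi W_\infty\phi\Big]_{t'}^t\bigg).$$
Since $-\Delta W_\infty$ is $8\pi^2$ times the Dirac mass in $\R^4$,
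\begin{equation}\label{I}
|\mathcal I[\phi]|\lesssim\sup_{[t',t]}\|\phi\|_{L^3(B^+_{1/8})},\qquad\mathcal I[h]=\int_{t'}^th(0,s)\,ds\quad\text{for even caloric }h .
\end{equation}

\begin{lemma}\label{law}
There is a constant $c_0$ such that $F(\mu)=\int_0^\mu(\log\frac1s+c_0)\,ds$ satisfies, for $t'<t$ in $J_{3/4}$ and $\cN=\cN(3/4)$,
$$F(\mu(t))-F(\mu(t'))=\mathcal I[w]+O\big((\lambda^{1/2}+\varpi+\cN)\cN+\kappa\big).$$
\end{lemma}

\begin{proof}
Test \eqref{weq} against $\chi W_0$:
$$\int\chi W_0U_t=\int w\,\Delta(\chi W_0)-\frac d{dt}\int\chi W_0w+\int\chi w\,\pp_tW_0+\int_\pp\chi W_0\big((2P+w)w+2UP\big).$$
By \eqref{W} and the oddness of $W_i$ in $x_i-\xi_i$, the left side is
$$4\pi^2\dot\mu\big(\log(1/\mu)+c_0\big)+O(\lambda|\dot p|).$$
In the first two terms on the right we replace $W_0$ by $W_\infty$. Since $\|W_0-W_\infty\|_{L^{4/3}(B_1^+)}\lesssim\lambda^{1/2}$, this costs $O(\lambda^{1/2}\cN)$ after integration in time. Finally, $|X|^{-3}$ is bounded in $L^{16/15}(B_1^+)$, and $|X|^{-2}$ is bounded in $L^{6/5}(B_1')$. So the last two terms are
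$$O\big(|\dot p|\|w\|_{16}+\|w\|_{12,\pp}^2+\varpi\|w\|_{12,\pp}+\kappa\big).$$
Integrate in time.
\end{proof}

\section{The outer problem and the reduced equation for $\mu(t)$}\label{s4}

In this section \eqref{dec} holds for $t<T$, and $a(t)\to0$ as $t\nearrow T$. Fix a center $(x_0,t_0)$ with $x_0\in\R^3$ and $t_0\le T$. Values of $p$ at $T$ are understood as limits. Put
$$I_r=(t_0-r^2,t_0+r^2)\cap(-\infty,T),\qquad Q_r=B_r^+(x_0)\times I_r .$$
We only use radii $r\le1$ for which $[\eps(t)]_{x_0,r}\le\delta_0$ on $I_r$. Let $P$ be a solution with $|P|+|P_t|\le\varpi|x-x_0|$, and let $w=\eps-P$. Define
\begin{gather*}
m(r)=r^{-6}\int_{Q_r}|w|,\qquad\lambda(r)=r^{-1}\sup_{I_r}\big(\mu+|\xi-x_0|\big),\\
\kappa(r)=\varpi r\lambda(r)\log\frac1{\lambda(r)},\qquad L(r)=\log\frac r{\sup_{I_{r/2}}\mu}.
\end{gather*}
Suppose $\lambda(r)+\varpi r^2\le\delta_0$. We rescale Lemma \ref{cacc}, letting $S$ tend to $T$ if necessary, and obtain
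\begin{equation}\label{sc}
r^{-1}\osc_{I_{3r/4}}p+\|\dot p\|_{L^2(I_{3r/4})}+\sup_{I_{3r/4}}\,[w]_{x_0,3r/4}\lesssim r\big(m(r)+\kappa(r)\big).
\end{equation}

From now on we translate the center to $(0,0)$. Fix $\zeta\in C_c^\infty(B_{1/2}\times(-\frac14,\frac14))$, radial in $x$ and equal to one on $B_{1/4}\times[-\frac1{16},\frac1{16}]$. Put $\zeta_r(x,t)=\zeta(x/r,t/r^2)$. The \emph{caloric part} of $w$ at scale $r$ is
$$h_r=G*\big((\pp_t\zeta_r+\Delta\zeta_r)w-2\operatorname{div}(w\nabla\zeta_r)\big).$$
It is linear in $w$, even in $x_4$, and caloric in $Q_{r/4}$. On $Q_{r/5}$ its derivatives of degree $i$ are $O(r^{-i}m(r))$. Moreover
\begin{equation}\label{rep}
\zeta_rw=h_r+G*\big(\zeta_r(\pp_t-\Delta)w\big).
\end{equation}
In particular, the caloric part of an even caloric function is that function itself in $Q_{r/4}$.

\subsection{One step}

\begin{prop}\label{step}
Let $M\ge m(r)$, let $\Lambda$ be large, and assume
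\begin{equation}\label{small}
\lambda(r)+rM+\varpi r^2\le e^{-\Lambda},\qquad\kappa(r)\le e^{-\Lambda}M .
\end{equation}
Then $L(r)\ge\Lambda$, and the following hold.
\begin{enumerate}
\item[(a)] $r^{-6}\int_{Q_{r/4}}|w-h_r|\lesssim M/\Lambda$.
\item[(b)] For $t',t\in I_{r/8}$,
$$L(r)\big(\mu(t)-\mu(t')\big)=\int_{t'}^th_r(0,s)\,ds+O\big(r^2M\Lambda^{-1/9}\big).$$
\item[(c)] In $Q_{r/40}$, the difference $h_{r/8}-h_r$ is the sum of a radial caloric function of size $O(M/\Lambda)$ and a caloric function of size $O(e^{-\Lambda}M)$. The corresponding bounds hold for their derivatives. The coefficient of $t^j$ in the Taylor expansion of $h_{r/8}-h_r$ is
$$r^{-2j-2}\int\dot\mu(t)\,\varphi_j(t/r^2)\,dt+O\big(r^{-2j}e^{-\Lambda}M\big),$$
where $\varphi_j$ is a fixed smooth function supported in $[-\frac14,0]$, with
$$\int t^j\varphi_j(t)\,dt=-\log8 .$$
\end{enumerate}
\end{prop}

\begin{proof}
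Let $r=1$ and $L=L(1)$. By Lemma \ref{cacc}, $\cN(3/4)\lesssim M$. So Lemma \ref{law} and \eqref{I} give $\osc_{I_{1/2}}F(\mu)\lesssim M$, and hence
$$\osc_{I_{1/2}}\mu\lesssim M/L.$$
If $\underline\mu$ and $\bar\mu$ are the infimum and supremum of $\mu$ on $I_{1/2}$, then $\int_{\underline\mu}^{\bar\mu}\log(\bar\mu/s)\,ds\le\bar\mu-\underline\mu$. Therefore
\begin{equation}\label{lin}
L\big(\mu(t)-\mu(t')\big)=\mathcal I[w]+O(M/\Lambda),\qquad t',t\in I_{1/2}.
\end{equation}

After even extension,
\begin{equation}\label{src}
(\pp_t-\Delta)w=-\dot\mu W_\infty+f,\qquad f=\dot\mu W_\infty-U_t+2(\pp_\nu w)\delta_\pp .
\end{equation}
The mass of $f(\cdot,t)$ in $B_{1/2}$ is
$$O\big(\lambda|\dot p|+(\lambda+\varpi)\|w\|_{12,\pp}+\|w\|^2_{12,\pp}+\kappa\big).$$
So its mass in $B_{1/2}\times I_{1/2}$ is $O(e^{-\Lambda}M)$. With $\tilde\mu=\mu-\mu(0)$ we have
$$G*(\zeta\dot\mu W_\infty)=\zeta\tilde\mu W_\infty+G*\big(\tilde\mu\,(\Delta-\pp_t)(\zeta W_\infty)\big),$$
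and $(\Delta-\pp_t)(\zeta W_\infty)$ is a finite measure at each time. Hence \eqref{rep} gives
$$\sup_{I_{1/4}}\|w-h_1\|_{L^1(B_{1/4})}\lesssim M/\Lambda .$$
This proves (a). Interpolation with the bound $O(M)$ in $L^4$ gives $\|w-h_1\|_{L^3(B_{1/8})}\lesssim M\Lambda^{-1/9}$ on $I_{1/8}$. Now (b) follows from \eqref{lin} and \eqref{I}.

By \eqref{rep}, in $Q_{1/32}$ we have
$$h_{1/8}-h_1=G*\big((\zeta-\zeta_{1/8})(f-\dot\mu W_\infty)\big).$$
For points of $Q_{1/40}$ the kernel is smooth on the support of the source. The part coming from $f$ is thus $O(e^{-\Lambda}M)$. The other part is radial, and it is $O(\osc_{I_{1/2}}\mu)$ after an integration by parts in time. The formula for the coefficient holds with
$$\varphi_j(t)=-\frac2{j!}\int_{\R^4}(\zeta-\zeta_{1/8})(x,t)\,(\pp_t^jG)(x,-t)\,|x|^{-2}dx .$$
Substitute $t=-\tau$ and $x=\sqrt\tau y$ in $\int t^j\varphi_j\,dt$. Frullani's formula in $\tau$ gives
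$$\int t^j\varphi_j\,dt=-\frac{2(-1)^j}{j!}\log64\int_{\R^4}(\pp_t^jG)(y,1)|y|^{-2}dy=-\log8,$$
because $\int G(y,\tau)|y|^{-2}dy=1/(4\tau)$.
\end{proof}

\subsection{Iteration}

We begin with a rough bound, which makes the nonlinear terms summable.

\begin{lemma}\label{morrey}
Let $P=0$ and $\xi(0)=0$, and assume $\lambda(1)+m(1)\le\sigma$ with $\sigma$ small. Then, for $\mu(0)/\sigma\le r\le1$,
$$m(r)\lesssim r^{-1/2}m(1),\qquad\lambda(r)\le\mu(0)/r+C\sigma r^{1/2}.$$
\end{lemma}

\begin{proof}
Let $\vartheta<\frac15$. As long as \eqref{small} holds with $M=m(r)$, Proposition \ref{step}(a) and \eqref{sc} give
$$m(\vartheta r)\le C(1+\vartheta^{-6}/\Lambda)\,m(r),\qquad\lambda(\vartheta r)\le\frac{\mu(0)}{\vartheta r}+C\vartheta^{-1}r\,m(r).$$
Fix $\vartheta$, and then $\Lambda$, so that the first factor is at most $\vartheta^{-1/2}$. For small $\sigma$ the claim follows by induction over $r=\vartheta^n$.
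\end{proof}

Let $r_n=8^{-n}$, and abbreviate $h_{r_n}$ and $L(r_n)$ to $h_n$ and $L_n$. Fix an integer $d\ge0$. Let $H_n$ be the homogeneous part of degree $d$ in the Taylor expansion of $h_n$. If $d=2l-2$, write
$$H_n=A_nR_{l-1}+H_n^\perp,\qquad H_n^\perp(0,t)\equiv0 .$$
If $d$ is odd, put $A_n=0$ and $H_n^\perp=H_n$. In the next proposition the constants may depend on $d$.

\begin{prop}\label{lev}
Let $N\le\infty$, $D\ge m(1)$ and $M_n=m(r_n)+Dr_n^{d+7/8}$. Assume that \eqref{small} holds for $(r_n,M_n,\Lambda_n)$, $0\le n\le N$, where
$$\Lambda_n\ge\Lambda_*,\qquad|\Lambda_{n+1}-\Lambda_n|\le1,\qquad\sum_n\Lambda_n^{-10/9}\le1,$$
and $\Lambda_*$ is large. If $N<\infty$, assume that $h_N$ has no Taylor terms of degree less than $d$. If $N=\infty$, assume $m(r)=O(r^{d-3/4})$.
\begin{enumerate}
\item[(i)] We have $M_n\lesssim Dr_n^d$ and $|H_{n+1}^\perp-H_n^\perp|\lesssim e^{-\Lambda_n}D$. The Taylor coefficients of $h_0$ of degree less than $d$ are $O(D/\Lambda_0)$.
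\item[(ii)] Suppose also that $\Lambda_n=\Lambda_0+\frac14\log(1/r_n)$, and that $H_N^\perp=0$ (if $N=\infty$, that $H_n^\perp\to0$). Then
\begin{equation}\label{Mn}
|H_n^\perp|\lesssim e^{-\Lambda_n}D,\qquad M_n\lesssim r_n^d\big(|A_n|+r_n^{1/4}D\big).
\end{equation}
If $d=2l-2$, then
\begin{equation}\label{An}
A_{n+1}=\gamma_nA_n+O\big(r_n^{1/4}D/\Lambda_n\big),\qquad\gamma_n=1-\frac{\log8}{L_{n-1}}+O\big(\Lambda_n^{-10/9}\big),
\end{equation}
with $\gamma_0=1$. Moreover, for $t\in I_{r_{n+1}}$,
\begin{equation}\label{mun}
L_n\big(\mu(t)-\mu(0)\big)=\frac{A_n}l\,t^l+O\Big(r_n^{2l}\big(\Lambda_n^{-1/9}|A_n|+r_n^{1/4}D\big)\Big).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Put $\hat M_n=r_n^{-d}M_n$ and
$$\cM_n=\sup_{0\le i\le N}8^{-\frac78|n-i|}\hat M_i .$$
These numbers are finite. When $N=\infty$, the Taylor coefficients of $h_n$ of degree less than $d$ tend to zero. So in both cases the corresponding coefficients of $h_n$ are those of $-\sum_{n\le i<N}(h_{i+1}-h_i)$. To estimate the Taylor remainder of degree greater than $d$, we use instead $h_n=h_0+\sum_{i<n}(h_{i+1}-h_i)$. Proposition \ref{step}(c) gives
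\begin{equation}\label{l1}
r_n^{-d}\sup_{Q_{r_{n+1}}}|h_n-H_n|\lesssim\sum_i8^{-|n-i|}\frac{\hat M_i}{\Lambda_i}+r_nD\lesssim\frac{\cM_n}{\Lambda_n}+r_nD ,
\end{equation}
where we used $\Lambda_n/\Lambda_i\le1+|n-i|$. It also gives
\begin{equation}\label{l2}
|H_{n+1}-H_n|\lesssim\cM_n/\Lambda_n,\qquad|H_{n+1}^\perp-H_n^\perp|\lesssim e^{-\Lambda_n}\cM_n .
\end{equation}
By Proposition \ref{step}(a) and \eqref{l1},
$$\hat M_{i+1}\lesssim|H_i|+\cM_i/\Lambda_*+r_i^{7/8}D,\qquad\hat M_0\le2D.$$
Since $\cM_i\le8^{\frac78|n-i|}\cM_n$, summing \eqref{l2} between $i$ and $n$ yields
$$\hat M_i\lesssim|H_n|+8^{\frac78|n-i|}\big(\cM_n/\Lambda_*+r_n^{7/8}D\big).$$
For large $\Lambda_*$ we conclude that
\begin{equation}\label{l3}
\cM_n\lesssim|H_n|+r_n^{7/8}D .
\end{equation}

Let $d=2l-2$. Proposition \ref{step}(b) and \eqref{l1} give, for $t\in I_{r_{n+1}}$,
\begin{equation}\label{l4}
L_n\big(\mu(t)-\mu(0)\big)=\frac{A_n}l\,t^l+O\big(r_n^{2l}(\Lambda_n^{-1/9}\cM_n+r_nD)\big).
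\end{equation}
Insert this formula, with index $n-1$, into Proposition \ref{step}(c) at scale $r_n$, integrating the error by parts. Then replace $A_{n-1}$ by $A_n$ using \eqref{l2}. For $n\ge1$ the result is
\begin{equation}\label{l5}
A_{n+1}=\Big(1-\frac{\log8}{L_{n-1}}\Big)A_n+O\big(\Lambda_n^{-10/9}\cM_n+r_nD/\Lambda_n\big).
\end{equation}
For $n=0$ we simply have $A_1-A_0=O(D/\Lambda_0)$.

By \eqref{l2}, \eqref{l3} and \eqref{l5}, the quantity $y_n=|A_n|+|H_n^\perp|$ satisfies
$$y_{n+1}\le\big(1+C\Lambda_n^{-10/9}\big)y_n+Cr_n^{7/8}D,$$
for either parity of $d$. Hence $\cM_n\lesssim D$. This proves (i); its last assertion comes from the sum over $i\ge0$ used for \eqref{l1}.

In case (ii), summing \eqref{l2} from $n$ to $N$ gives $|H_n^\perp|\lesssim e^{-\Lambda_n}D$. So $\cM_n\lesssim|A_n|+r_n^{1/4}D$. Substitute this in \eqref{l4} and \eqref{l5}.
\end{proof}

In case (ii) with $d$ even, put $\Gamma_n=\gamma_0\cdots\gamma_{n-1}$. Since $1-C/\Lambda_n\le\gamma_n\le1+C\Lambda_n^{-10/9}$,
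\begin{equation}\label{Gam}
r_n^{1/8}\le\Gamma_n\le C,\qquad\frac{A_n}{\Gamma_n}=A_0+\sum_{i<n}O\Big(\frac{r_i^{1/4}D}{\Lambda_i\Gamma_{i+1}}\Big)=A_0+O(D/\Lambda_0).
\end{equation}

\section{The rate at a simple bubbling point}\label{s5}

\begin{proof}[Proof of Theorem \ref{thm3}]
Translate $(q,T)$ to $(0,0)$ and choose $p(t)$ by \eqref{dec}. Then \eqref{simple} still holds, and $a(t)\to0$. Apply Lemma \ref{cacc} on a fixed small ball and on $[S_0,S]$, with $S_0$ close to $0$ and $S\nearrow0$. It shows that $\dot p\in L^2(S_0,0)$. Hence $\lambda(r)\to0$ as $r\to0$. For $P=0$ we also have $rm(r)\to0$, by \eqref{simple}. Lemma \ref{morrey} now gives
\begin{equation}\label{start}
m(r)=O(r^{-1/2}),\qquad\lambda(r)=O(r^{1/2}).
\end{equation}

\emph{Step 1. Polynomial solutions.} Let $E$ be a caloric polynomial, even in $x_4$, with $E(0,t)\equiv0$. Then the finite sum
$$P[E]=E-\sum_{i\ge0}\frac{x_4^{2i+1}}{(2i+1)!}(\pp_t-\Delta')^i\big(E(\tilde x,0,t)^2\big)$$
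solves \eqref{eq} exactly and vanishes on the line $x=0$. So it is an admissible choice of $P$ in Section \ref{s4}. Consider the statement
\begin{equation}\tag{$\mathcal S_d$}
\text{for some such $E$, the choice $P=P[E]$ gives } m(r)=O(r^{d-3/4}).
\end{equation}
By \eqref{start}, $(\mathcal S_0)$ holds.

Assume $(\mathcal S_d)$. By \eqref{sc}, $\lambda(r/2)\lesssim rm(r)+r\kappa(r)$. So a bound $\lambda=O(r^b)$ improves to $\lambda=O(r^{\min(b+1,\,d+1/4)})$. Thus
\begin{equation}\label{lam}
\lambda(r)=O(r^{d+1/4}),\qquad\kappa(r)=O\big(r^{d+5/4}|\log r|\big).
\end{equation}
Let $\rho$ be a small power of $1/8$, and let
$$M=m(r)+\big(m(\rho)+\rho^{d+7/8}\big)(r/\rho)^{d+7/8}.$$
By \eqref{start} and \eqref{lam}, condition \eqref{small} holds for $r\le\rho$ with $e^{-\Lambda}=r^{1/4}$. After rescaling $\rho$ to one, Proposition \ref{lev} applies with $N=\infty$.

By part (i), $H_n^\perp$ converges to a polynomial $H$, which is zero if $d=0$. Replace $E$ by $E+H$, with $H$ written in the original variables. This changes $P$ by $H+O(r^{d+2})$ on $Q_r$. So $(\mathcal S_d)$ still holds, and now $H_n^\perp\to0$. Hence part (ii) applies.

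\emph{Step 2. The alternative.} If $d$ is odd, \eqref{Mn} gives $(\mathcal S_{d+1})$. Let $d=2l-2$. By \eqref{Gam}, $A_n/\Gamma_n$ has a limit $A_*$.

If $A_*=0$, we sum the series in \eqref{Gam} from $n$ to infinity. Since $\Gamma_n/\Gamma_i\le(r_n/r_i)^{1/8}$ for $i\ge n$, we get $A_n=O(r_n^{1/4})$. Again \eqref{Mn} gives $(\mathcal S_{d+1})$.

Suppose $A_*\ne0$. Since $\Lambda_n\gtrsim n$, we have $\log|A_n|=O(\log n)$. So \eqref{mun} becomes
\begin{equation}\label{fin}
L_n\,\mu(t)=\frac{A_n}l\big(t^l+o(r_n^{2l})\big),\qquad t\in I_{r_{n+1}} .
\end{equation}
By the definition of $L_{n+1}$,
$$L_{n+1}=(2l-1)n\log8+\log L_n+O(\log n).$$
This implies first $L_n=O(n)$, and then $L_n=(2l-1)n\log8+O(\log n)$. Consequently
$$\gamma_n=1-\frac1{(2l-1)n}+O(n^{-10/9}),$$
and $n^{1/(2l-1)}A_n$ has a nonzero limit. For $r_{n+2}^2\le|t|<r_{n+1}^2$ we have $n=(1+o(1))|\log|t||/\log64$. So \eqref{fin} gives
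$$\mu(t)=(\beta+o(1))\,|t|^l\,\big|\log|t|\big|^{-1-\frac1{2l-1}},\qquad\beta\neq0 .$$
Of course $\beta>0$, since $\mu>0$.

If this case never occurs, then $(\mathcal S_d)$ holds for all $d$, and $\mu$ is flat by \eqref{lam}.

\emph{Step 3. The pointwise bound.} From now on $P=0$. In all cases $m(r)\to0$. Indeed, either $(\mathcal S_1)$ holds, or $l=1$ and \eqref{Mn} applies with $A_n\to0$.

Fix a small $\sigma$. For small $\rho$ and $-\rho^2<t_0<0$, take $(\xi(t_0),t_0)$ as the new center, and rescale $\rho$ to one. Then $m(1)\le D$, where $D$ is a constant times the old value of $\rho\,m(2\rho)$. We may assume $\lambda(1)+D\ll\sigma$. Let $N$ be the largest integer with $r_N\ge\mu(t_0)/\sigma$. By Lemma \ref{morrey}, the hypotheses of Proposition \ref{lev} hold with $d=0$ and
$$\Lambda_n=\log(1/C\sigma)+\min(n,N-n).$$
So $m(r)\lesssim D$ for $r_N\le r\le1$.

Given $x$ with $|x-\xi(t_0)|\le\frac12$, put $r=\max(r_N,2|x-\xi(t_0)|)$. By \eqref{sc}, $p$ oscillates by $O(Dr^2)$ on $I_{3r/4}$. Hence $|X|\gtrsim\sigma r$ on $B_{r/8}^+(x)\times I_{3r/4}$. We apply Lemma \ref{ereg} there, with $\phi=\eps$, $V=2U$ and $f=-U_t$. Using \eqref{sc} again, we get $|\eps(x,t_0)|\le C_\sigma D$.

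In the original variables this says that $\sup_{Q_{\rho/4}}|\eps|\lesssim m(2\rho)$, which tends to zero.

\emph{Step 4. The sign.} The even extension of $u$ is a supersolution of the heat equation. If $u\ge0$ in some $Q_r$, then $u\ge c>0$ in $Q_{r/2}$, by comparison with the Dirichlet heat kernel of a ball. On the other hand, $u(x,t)=\eps(x,t)+o(1)$ as $t\nearrow0$ for fixed $x\ne0$. For small $x$ this contradicts Step 3.
\end{proof}

\section{Exclusion of flat rates}\label{s6}

\subsection{Regularity of the remainder}

\begin{lemma}\label{glob}
Let $u_0\in L^\infty\cap\dot H^1$. Suppose that $(q_j,T)$, $1\le j\le k$, are simple bubbling points, and that $u$ is bounded outside every neighbourhood of the $q_j$. Choose $p_j(t)$ by \eqref{dec}. Then $u-\sum_jU_{p_j}$ converges in $L^\infty\cap\dot H^1$ to a continuous function vanishing at each $q_j$.

If $\chi_j$ are cut-offs around $q_j$ with disjoint supports, the trace of $\tilde\eps=u-\sum_j\chi_jU_{p_j}$ is bounded in $L^\infty\cap\dot H^{3/4}(\R^3)$ for $t$ near $T$.
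\end{lemma}

\begin{proof}
By Theorem \ref{thm3} and \eqref{mod}, $\tilde\eps$ and $\dot p_j$ are bounded on some interval $[t_1,T)$. Away from the $q_j$, the solution is uniformly H\"older continuous up to time $T$. Together with Theorem \ref{thm3}, this proves the uniform convergence and the properties of the limit.

We have
$$(\pp_t-\Delta)\tilde\eps=f_1+2(\tilde\eps^2+f_2)\delta_\pp,$$
with $f_1$ bounded in $L^{7/4}(\R^4)$ and $f_2$ bounded in $L^2(\R^3)$. Write $\tilde\eps=e^{(t-t_1)\Delta}\tilde\eps(t_1)+\phi$. The first term is bounded in $L^\infty\cap\dot H^1$, so $\|\tilde\eps^2\|_{2,\pp}\lesssim1+\|\phi\|_{2,\pp}$. For bounded $\tau$,
$$\|e^{\tau\Delta}(f_1+g\delta_\pp)\|_{H^{5/4}}\lesssim\tau^{-7/8}\big(\|f_1\|_{7/4}+\|g\|_{2,\pp}\big).$$
By the singular Gronwall lemma, $\phi$ is bounded in $H^{5/4}(\R^4)$. Its Duhamel integral then converges in that space as $t\nearrow T$. The remaining claims follow.
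\end{proof}

\subsection{Time derivatives of small solutions}

Let $\A$ be the Wiener algebra of functions $f=\int\hat f(\eta)e^{ix\cdot\eta}d\eta$, with norm $\|\hat f\|_{L^1}$. We use it on $\R^4$ and on $\R^3$. Taking the trace does not increase the norm. The trace $g$ of the solution $\psi$ of \eqref{eq} with data $\psi^0$ at time $s$ solves
\begin{equation}\label{volt}
g(t)=e^{(t-s)\Delta}\psi^0\big|_{x_4=0}+\int_s^t\frac{e^{(t-t')\Delta'}g(t')^2}{\sqrt{\pi(t-t')}}\,dt' .
\end{equation}
The operators $e^{z\Delta}$ are contractions of $\A$ for $\Re z\ge0$. Integrating along segments and using the contraction principle, we find $\eta_*\in(0,\frac1{16})$ with the following property. If $\|\psi^0\|_\A\le2\eta_*$, then $\psi$ exists on $[s,s+2]$, and $g$ extends holomorphically to
$$\{\Re t>s,\ |t-s|<2\}.$$
Both $\psi$ and $g$ have norm at most $2\|\psi^0\|_\A$. For $-1\le s<0$ this half-disc contains the disc $|t|<|s|$.

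Fix an integer $n\ge2$ and define
$$\cT[\psi]=\frac{(-1)^n}{n!}\,\pp_t^n\psi(0,0).$$
Suppose that $\psi(0,t)$ is holomorphic and bounded by $|t+\tau|^{-b}$ near the disc $|t|\le\tau(1-\frac1n)$, where $b>1$. At the boundary point $t=-\tau(1-\frac1n)e^{i\vartheta}$, $|\vartheta|\le\pi$, we have $|t+\tau|\gtrsim\tau(\frac1n+|\vartheta|)$. So Cauchy's formula gives
\begin{equation}\label{cau}
|\cT[\psi]|\lesssim n^{b-1}\tau^{-n-b}.
\end{equation}
For $\Re z>0$ we have $|G(y,z)|\lesssim|z|^{-2}$ and $|G(y,z)-G(0,z)|\lesssim|y|^2|z|^{-3}$. Also $\cT[(t+\tau)^{-2}]=(n+1)\tau^{-n-2}$. Hence
\begin{equation}\label{pos}
\begin{aligned}
|\cT[G(x-y,t+\tau)]|&\lesssim n\tau^{-n-2}&&\text{for all }y,\\
\cT[G(x-y,t+\tau)]&\gtrsim n\tau^{-n-2}&&\text{if }|y|^2\le c\tau/n .
\end{aligned}
\end{equation}

The next lemma shows that the nonlinearity does not destroy this positivity. The use of the Wiener algebra to obtain a dispersive bound goes back to Journ\'e, Soffer and Sogge \cite{JSS}.

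\begin{lemma}\label{dyson}
Let $0<\tau\le1$, $\theta=\tau/n^2$ and $s=-\tau+\theta$. Let $\psi$ and $\psi'$ be solutions whose norms in $\A$ at time $s$ are at most $2\eta_*$. Assume $\psi'(s)-\psi(s)=e^{\theta\Delta}\phi$ with $\phi\in L^1(\R^4)$. Then
$$\cT[\psi']-\cT[\psi]=\cT\big[e^{(t+\tau)\Delta}\phi\big]+O\big(n^{1/2}\tau^{-n-3/2}\|\phi\|_1\big).$$
\end{lemma}

\begin{proof}
Let $\Re z_i\ge0$, let $z=\sum z_i$ have positive real part, and let $y,b_i\in\R^3$. We claim that
\begin{equation}\label{gauss}
\Big|\int_{\R^3}\exp\Big(-iy\cdot\eta-\sum_iz_i|\eta+b_i|^2\Big)d\eta\Big|\le(\pi/|z|)^{3/2}.
\end{equation}
Indeed, write the exponent as $-\Psi(\eta)$ with $\Psi(\eta)=\Psi(\eta_c)+z(\eta-\eta_c)\cdot(\eta-\eta_c)$. The integral is $(\pi/z)^{3/2}e^{-\Psi(\eta_c)}$. Taking $\eta=\Re\eta_c$ shows that $\Re\Psi(\eta_c)\ge\Re\Psi(\Re\eta_c)\ge0$.

The trace of $\psi'-\psi$ solves the linear version of \eqref{volt}, with potential $V=\psi+\psi'$ and free term $e^{(t+\tau)\Delta}\phi$. We iterate this equation along the segment from $s$ to $t$. In the $m$-th iterate, expand each factor $V$ into plane waves and $\phi$ into point masses. At $x=0$ the tangential integral has the form \eqref{gauss}, with $z=t+\tau$. The normal direction contributes $m+1$ factors of modulus at most $C|t_{i+1}-t_i|^{-1/2}$, where $t_0=s$, $t_{m+1}=t$, and $t_1,\dots,t_m$ are the integration variables. For the first factor we use $|t_1+\tau|\ge|t_1-s|$. So the $m$-th iterate is bounded by
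$$C^{m+1}\frac{|t-s|^{(m-1)/2}}{\Gamma((m+1)/2)}\,|t+\tau|^{-3/2}\|\phi\|_1 .$$
The sum over $m\ge1$ is $O(|t+\tau|^{-3/2}\|\phi\|_1)$ in the disc $|t|<|s|$. Apply \eqref{cau} with $b=\frac32$.
\end{proof}

\subsection{The contradiction}

\begin{prop}\label{noflat}
In the setting of Lemma \ref{glob} with $k=1$, the scale $\mu$ is not flat.
\end{prop}

\begin{proof}
Suppose that $\mu$ is flat, and translate $(q,T)$ to $(0,0)$. By Section \ref{s5}, $(\mathcal S_d)$ holds for every $d$.

\emph{Step 1. Normalization.} Write $u^2=\tilde\eps^2+F$ on the boundary, so that $\|F\|_{1,\pp}\lesssim\mu$. Consider Duhamel's formula for $u(-\rho^2)$, starting from a fixed time close to $0$. Let $\phi^0$ be the contribution of $F$ from the times in $[-2\rho^2,-\rho^2]$, and let $\psi^0$ be the rest. Then $\|\phi^0\|_1=O(\rho^b)$ for every $b$.

The norm $\|\psi^0\|_\A$ is bounded as $\rho\to0$. Indeed, $L^\infty\cap\dot H^{3/4}$ is an algebra, $\int\mu(s)s^{-2}ds<\infty$, and
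$$\|e^{\tau\Delta}(g\delta_\pp)\|_\A\lesssim\min\big(\tau^{-7/8}\|g\|_{\dot H^{3/4}},\ \tau^{-2}\|g\|_{1,\pp}\big),\qquad\|e^{\tau\Delta}f\|_\A\lesssim\tau^{-1/2}\|f\|_{\dot H^1}.$$

Let $n_0$ be a large integer, to be fixed below. Rescaling by a sufficiently small $\rho$, we may assume
$$|\eps|\le\tfrac18,\qquad|\dot p|\le1\qquad\text{for }x\in\HH,\ -1\le t<0,$$
and that the following holds with $n=n_0$, $\sigma=1$ and $\|\psi^0\|_\A\le\eta_*/4$:
\begin{equation}\label{state}
u(-\sigma)=\psi^0+\phi^0,\qquad\|\phi^0\|_1\le n^{-8},\qquad\mu(t)\le(|t|/n)^8\quad(-\sigma\le t<0).
\end{equation}

We also need the bound
\begin{equation}\label{xi}
|\xi(t)|^2\lesssim\sup_{[t,0)}\mu=:r^2 .
\end{equation}
To prove it, test $\Delta\eps=\eps_s+U_s$ against $\chi W_i$, $i=1,2,3$, where $\chi$ is a cut-off at scale $r$ centered at $\xi(s)$. By symmetry, $\int\chi W_iU_s=\dot\xi_i\int\chi W_i^2$, and $\int\chi W_i^2$ is a positive constant up to $O(r^2)$. By \eqref{W}, each of
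$$\int\eps\,\Delta(\chi W_i),\qquad\int_\pp\chi W_i\eps^2,\qquad\int\eps\,\pp_s(\chi W_i),\qquad\int\chi W_i\eps$$
is $O(r)$. Integration over $[t,0)$ gives \eqref{xi}.

\medskip
\emph{Claim.} Suppose \eqref{state} holds with $n\ge n_0$, $\frac12\le\sigma\le1$ and $\|\psi^0\|_\A\le\eta_*/2$. Then it holds with $2n$ in place of $n$, with some $\sigma'\in[\sigma-2n^{-1/2},\sigma]$ in place of $\sigma$, and with $\|\psi^0\|_\A$ increased by at most $Cn^{-1/4}$.

\medskip
For large $n_0$ the Claim can be iterated indefinitely, with $\sigma$ staying above $\frac12$. It then gives $\mu=0$ on $[-\frac12,0)$, which is absurd. It remains to prove the Claim.

\emph{Step 2. A sequence of regular solutions.} Put
$$\tau_i=\sigma(1-n^{-2})^i,\qquad t_i=-\tau_i,\qquad\theta_i=t_{i+1}-t_i=\tau_in^{-2}.$$
Let $\psi_0$ be the solution with $\psi_0(t_0)=\psi^0$. Given $\psi_i$, put $\phi_i=u(t_i)-\psi_i(t_i)$, and let $\psi_{i+1}$ be the solution with
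$$\psi_{i+1}(t_{i+1})=\psi_i(t_{i+1})+e^{\theta_i\Delta}\phi_i .$$
By Duhamel's formula,
\begin{equation}\label{phi}
\phi_{i+1}=2\int_{t_i}^{t_{i+1}}e^{(t_{i+1}-s)\Delta}\big(F_i(s)\delta_\pp\big)ds,\qquad F_i=u^2-\psi_i^2 .
\end{equation}

Assume inductively that $\|\psi_i(t_i)\|_\A\le\eta_*$, so that $|\psi_i|\le\frac18$. Where $U\ge1$ we have $F_i\asymp U^2$; in particular $F_i>0$. Elsewhere $|F_i|\le2|u-\psi_i|$. Let $f_{i+1}^+$ and $f_{i+1}^-$ be the integrals of $|F_i|$ over these two parts of $\R^3\times[t_i,t_{i+1}]$. They are finite, since $u-\psi_i$ solves a linear problem with bounded potential and integrable data. Using $\|e^{\tau\Delta}\phi\|_{1,\pp}\lesssim\tau^{-1/2}\|\phi\|_1$ and absorbing a small term, we get
\begin{equation}\label{ff}
f_{i+1}^+\asymp\int_{t_i}^{t_{i+1}}\mu,\qquad f_{i+1}^-\lesssim\frac{\sqrt{\tau_i}}n\big(\|\phi_i\|_1+f_{i+1}^+\big),\qquad\|\phi_{i+1}\|_1\le2(f_{i+1}^++f_{i+1}^-).
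\end{equation}
By induction, $\|\phi_i\|_1\lesssim(\tau_i/n)^8$. Hence
$$\sum_i\|e^{\theta_i\Delta}\phi_i\|_\A\lesssim\sum_i\theta_i^{-2}\|\phi_i\|_1\lesssim n^{-2}.$$
Duhamel's formula across the steps gives
\begin{equation}\label{wien}
\|\psi_i(t_i)\|_\A\le\|\psi^0\|_\A+Cn^{-2}+C\eta_*^2(t_i-t_0)^{1/2}.
\end{equation}
If $\eta_*$ was chosen small, this is at most $\eta_*$, and the induction closes.

\emph{Step 3. For fixed $n$, $\cT[\psi_i]\to0$ as $i\to\infty$.} Since $\mu$ is flat and $\tau_i\to0$, \eqref{ff} shows that
$$\sup_{[t_i,t_{i+1}]}\|u-\psi_i\|_1=O(\tau_i^b)\quad\text{for every }b.$$
Let $P$ be the polynomial solution given by $(\mathcal S_d)$, and put $r=\sqrt{\tau_i}$. The mean of $|\psi_i-P|$ over $B_r^+\times[t_i,t_{i+1}]$ is then $O(r^{d-1})$. There $\psi_i-P$ solves a linear problem with bounded potential, and $P(0,t)=0$. So local boundedness gives $\psi_i(0,t)=O(r^{d-1})$ on the second half of $[t_i,t_{i+1}]$.

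The function $t\mapsto\psi_i(0,\tau_it)$ is holomorphic and bounded by one in the unit disc. We have just shown that it is $O(r^{d-1})$ on a segment which does not depend on $i$. By the two constants theorem it is $O(r^{c(d-1)})$ for $|t|\le\frac12$, with $c=c(n)>0$. Thus $\cT[\psi_i]=O(r^{c(d-1)-2n})$, and we take $d$ large.

\emph{Step 4. Positivity.} Put $\omega_i=n\tau_i^{-n-2}$, so that $\omega_i\le\omega_{i+1}\le2\omega_i$. By \eqref{xi} and \eqref{state}, the set $\{U\ge1\}$ at time $s$ lies in $|y|^2\lesssim(|s|/n)^8$. So \eqref{pos}, \eqref{phi} and Lemma \ref{dyson} give, for $i\ge1$ and large $n_0$,
$$\cT[\psi_{i+1}]-\cT[\psi_i]\ge\omega_i\big(cf_i^+-Cf_i^-\big).$$
For $i=0$ the left side is $O(\omega_0\|\phi_0\|_1)=O(\sigma^{-n})$. Also $|\cT[\psi_0]|\le\sigma^{-n}$, by Cauchy's estimate. By \eqref{ff}, for every $I$,
$$\sum_{i=1}^I\omega_if_i^-\lesssim\frac1n\Big(\omega_0\|\phi_0\|_1+\sum_{i=1}^I\omega_if_i^+\Big).$$
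Summing over $i$ and using Step 3, we conclude that
\begin{equation}\label{key}
\sum_{i\ge1}\omega_i\big(f_i^++f_i^-\big)\lesssim\sigma^{-n}.
\end{equation}
The constant does not depend on $n$.

Since $|\dot\mu|\le1$ and $\mu(0)=0$, it follows from \eqref{ff} and \eqref{key} that
$$\mu(t)^2\le2\int_t^0\mu\lesssim(|t|/\sigma)^n,\qquad\|\phi_i\|_1\lesssim(\tau_i/\sigma)^n .$$
Let $i$ be the first index with $\tau_i\le\sigma(1-n^{-1/2})$. Then $(\tau_i/\sigma)^n\le e^{-\sqrt n}$. So \eqref{state} holds with $2n$, with $\sigma'=\tau_i$, and with the decomposition $u(t_i)=\psi_i(t_i)+\phi_i$. The bound on the norm in $\A$ is \eqref{wien}. The Claim is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For $t$ near $T$ we can choose $p(t)$ by \eqref{dec}. If the remainder is bounded, this changes the parameters by $O(\mu^2)$, so the new remainder is bounded too. Then $\dot p$ is bounded, by \eqref{mod}. If the remainder converges in $\dot H^1$, so does the new one. Then the energy is bounded, $u_t\in L^2_{x,t}$, and $\dot p\in L^2$ by \eqref{mod}.

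In both cases $\xi$ has a limit $q$, and $(q,T)$ is a simple bubbling point. The solution is bounded away from $q$. In the second case this follows from Lemma \ref{ereg}, applied on balls of a small fixed radius. Now use Theorem \ref{thm3}, Proposition \ref{noflat} and Lemma \ref{glob}.
\end{proof}

\section{Construction of the blow-up solutions}\label{s7}

By scaling and translation we work on the time interval $[-1,0)$. The small parameter will be the amplitude $\delta$ of a perturbation. Put $\hat\delta=\delta/\log(1/\delta)$.

\subsection{The initial data}

We center polynomials at $(q_j,0)$. Let $E_j$ be the space of caloric polynomials which are even in $x_4$, have degree at most $2l_j-2$, and have no term $t^{l_j-1}$. For an even caloric function $h$, let $\Pi_jh\in E_j$ be its Taylor polynomial of degree $2l_j-2$, minus the appropriate multiple of $R_{l_j-1}$.

\begin{lemma}\label{data}
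There are $\rho\in(0,\frac12)$ and functions $\varphi_b\in C_c^\infty(\overline{\HH})$, affine in $b=(b_j)\in\prod_jE_j$, with the following properties.
\begin{enumerate}
\item The balls $B_{4\rho}(q_j)$ are disjoint, and $\varphi_b$ vanishes on them.
\item The Taylor polynomial of degree $2l_j-2$ of $\Phi_b=e^{(t+1)\Delta}\varphi_b$ at $(q_j,0)$ is $(-1)^{l_j}l_jR_{l_j-1}+b_j$.
\item The function $\omega_j(t)=\int_0^t\Phi_0(q_j,s)\,ds$ satisfies $\frac12|t|^{l_j}\le\omega_j(t)\le2|t|^{l_j}$ on $[-1,0]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $l=\max l_j$, and let $\pi_j$ be even caloric polynomials of degree at most $2l_j-2$. We use the Runge theorem for elliptic operators with constant coefficients \cite{Mal}: solutions near a compact set with connected complement are uniform limits of entire solutions. For $\Delta^l$, entire solutions are in turn limits of polynomial ones. Spaces of jets are finite dimensional, so there is a polynomial $g$ with $\Delta^lg=0$ whose jet of order $2l$ at each $q_j$ is exactly that of $\pi_j(\cdot,0)$. We may take $g$ even in $x_4$ and linear in $(\pi_j)$. The caloric polynomial
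$$\Phi=\sum_{i<l}\frac{t^i}{i!}\Delta^ig$$
has Taylor polynomial $\pi_j$ at $(q_j,0)$, and $\Phi(q_j,t)=\pi_j(q_j,t)$ for all $t$.

Cut off $\Phi(\cdot,-1)$ outside a large ball and inside tiny balls around the $q_j$. The resulting change of $\Phi$ tends to zero locally smoothly for $t>-1$, and the change of $\Phi(q_j,\cdot)$ tends to zero in $L^1(-1,0)$. So the linear map from $(\pi_j)$ to the new Taylor polynomials is close to the identity. Composing with its inverse gives (2). It also gives $\omega_j(t)=(1+o(1))|t|^{l_j}$ uniformly on $[-1,0]$, which is (3).
\end{proof}

Below, constants depend only on $k$, the $l_j$, $\rho$ and $\sup_{|b|\le1}\|\varphi_b\|_{C^1}$. The symbol $o(1)$ refers to $\delta\to0$. Let $\chi_j$ be a cut-off equal to one on $B_{2\rho}(q_j)$ and supported in $B_{3\rho}(q_j)$. For $z=(p_j^0,\alpha_j,b_j)_{j}$ we take
$$u(-1)=\sum_j\chi_j\big(U_{p_j^0}+\alpha_jY_{p_j^0}\big)+\delta\varphi_b .$$

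Let $\|\cdot\|_*$ be the supremum of the $H^1$ norms over unit balls. Let $\mathcal O$ be the set of pairs $(z,S)$, with $S\in[-1,0]$ and $|b|<1$, such that:
\begin{itemize}
\item the solution exists on $[-1,S]$;
\item near each $q_j$ it has a continuous decomposition \eqref{dec} with $p_j(-1)=p_j^0$;
\item on $[-1,S]$, with $\tilde\eps=u-\sum_j\chi_jU_{p_j}$,
\begin{equation}\label{tube}
0<\mu_j<4\hat\delta,\qquad|\xi_j-q_j|<\delta^{3/4},\qquad\|\tilde\eps\|_*<\delta^{3/4}.
\end{equation}
\end{itemize}
The set $\mathcal O$ is bounded. It is relatively open, by continuous dependence in $L^\infty\cap H^1$. Note that $a_j(-1)=\alpha_j$. We write $h_{j,r}$ for the caloric part of $u-U_{p_j}$ at scale $r$ and center $(q_j,0)$.

\begin{lemma}\label{apri}
Let $(z,S)\in\mathcal O$, and let $a_j(S)=0$ for all $j$. Then $\|\tilde\eps\|_*\lesssim\delta$ on $[-1,S]$, $\|\dot p_j\|_{L^2}\lesssim\delta$, and
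\begin{equation}\label{mu1}
\mu_j(t)=\mu_j(S)+\hat\delta\int_S^t\Phi_b(q_j,s)\,ds+o(\hat\delta).
\end{equation}
If $S=0$ and $\rho/8\le r\le\rho$, the Taylor coefficients of $h_{j,r}-\delta\Phi_b$ of any fixed degree are $O(\hat\delta)$.
\end{lemma}

\begin{proof}
By \eqref{tube}, the integral of $u^2$ over any unit ball of $\R^3$ is $O(\hat\delta)$. Duhamel's formula then gives
\begin{equation}\label{L1}
\sup_{x,t}\|\tilde\eps-\delta\Phi_b\|_{L^1(B_1(x))}\lesssim\hat\delta .
\end{equation}
This proves the last assertion.

Cover $[-1,S]$ by a bounded number of short intervals. On $B_{2\rho}^+(q_j)$ apply Lemma \ref{cacc}. Here $D_1=0$, and $D_0\lesssim\hat\delta$ because the initial remainder is a multiple of $Y_{p_j^0}$. Elsewhere apply the version without a bubble, or interior estimates for the heat equation. We obtain the bounds on $\tilde\eps$ and $\dot p_j$.

Interpolating with \eqref{L1}, we see that $\tilde\eps-\delta\Phi_b=o(\delta)$ in $L^3$ near $q_j$. For $\mu\le4\hat\delta$ we have $F(\mu)=\mu\log(1/\delta)+o(\delta)$. So Lemma \ref{law} and \eqref{I} give \eqref{mu1}.
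\end{proof}

\subsection{The parameter problem}

We solve a path of equations for $z$, in three stages. In every stage $(z,S)\in\mathcal O$, and we require
$$\xi_j(S)=q_j,\qquad a_j(S)=0\qquad(1\le j\le k).$$
The remaining equations are as follows.
\begin{enumerate}
\item[(I)] $S$ goes from $-1$ to $0$, with $\mu_j(S)=\hat\delta(\omega_j(S)+\rho^{3/2})$ and $b_j=0$.
\item[(II)] $S=0$ and $s$ goes from $0$ to $1$, with $\mu_j(0)=\hat\delta\rho^{3/2}$ and $(1-s)b_j+s\delta^{-1}\Pi_jh_{j,\rho}=0$.
\item[(III)] $S=0$ and $r$ decreases from $\rho$ towards $0$, with $\mu_j(0)=\hat\delta r^{3/2}$ and $\delta^{-1}\Pi_jh_{j,r}=0$.
\end{enumerate}
Together they form a continuous homotopy, with as many equations as unknowns.

\begin{lemma}\label{zeros}
For small $\delta$, every solution of these equations satisfies $b=o(1)$ and
$$\mu_j\le(3+o(1))\hat\delta,\qquad|\xi_j-q_j|+\|\tilde\eps\|_*\lesssim\delta .$$
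On compact parts of the path, $\mu_j$ is bounded below by a positive constant. In stage (III), for $r^2\le|t|\le1$,
\begin{equation}\label{two}
\mu_j(t)\log\frac1{\mu_j(t)}\gtrsim\delta|t|^{l_j+1/16},\qquad\mu_j(t)\le\mu_j(0)+C\hat\delta|t|^{l_j}.
\end{equation}
\end{lemma}

\begin{proof}
In stages (I) and (II), Lemma \ref{apri} gives $b=o(1)$. It then gives $\mu_j=\hat\delta(\omega_j+\rho^{3/2}+o(1))$, and all claims follow.

Consider stage (III). We drop the index $j$, and use the notation of Section \ref{s4} with $P=0$ and center $(q_j,0)$. Write $r=8^{-N}\rho'$ with $\rho/8<\rho'\le\rho$. We rescale $\rho'$ to one, which affects only constants. Lemmas \ref{apri} and \ref{morrey} give
\begin{equation}\label{crit}
\lambda(r')+r'm(r')\lesssim\delta\,(r')^{1/2},\qquad r_N\le r'\le1 .
\end{equation}
The equation $\Pi_jh_{j,r}=0$ is exactly the terminal condition in Proposition \ref{lev}(ii). So that proposition applies, with
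$$d=2l-2,\qquad D=C\delta,\qquad\Lambda_0=\log(1/\delta)-C .$$
It yields $\Pi_jh_0=O(\hat\delta)$. By Lemma \ref{apri}, this holding for every $j$, we get $b=o(1)$. Hence
\begin{equation}\label{mu2}
\mu(t)=\mu(0)+\hat\delta\big(\omega_j(t)+o(1)\big)
\end{equation}
in the variables of Lemma \ref{apri}. That lemma also gives $(-1)^lA_0\asymp\delta$. So $(-1)^lA_n\asymp\delta\Gamma_n$, by \eqref{Gam}.

By \eqref{mun} and \eqref{Gam}, there is $n_1$, independent of $\delta$ and $r$, such that
$$L_n\big(\mu(t)-\mu(0)\big)\asymp\delta\,\Gamma_n|t|^l\qquad\text{for }r_{n+2}^2\le|t|<r_{n+1}^2,\quad n_1\le n\le N .$$
Here $\Lambda_0\le L_n\le\log(1/\mu(t))$ and $r_n^{1/8}\le\Gamma_n\le C$. This gives \eqref{two}, and $\mu(t)\ge\mu(0)$, for such $t$. If $N\ge n_1$ and $|t|<r_{N+2}^2$, then \eqref{mun} gives
$$|\mu(t)-\mu(0)|\le C\hat\delta r^2\le\mu(0)/2,$$
provided $n_1$ is large. If $N<n_1$, or if $|t|\ge r_{n_1+1}^2$, then \eqref{mu2} gives $\mu(t)\asymp\hat\delta$, as well as \eqref{two} when $|t|\ge r^2$.
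\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Fix a small $\delta$. Over a compact part of the path, the solution set is compact in $\mathcal O$. Indeed, the scales are bounded below by Lemma \ref{zeros}. So $u$ has small $L^3$ norm on boundary balls of a fixed radius. Lemma \ref{ereg}, together with local existence near $t=-1$, bounds $u$ uniformly. The solutions therefore converge when the parameters $z$ do, and the $p_j$ converge uniformly along a subsequence. By Lemma \ref{zeros}, the limit still satisfies the strict inequalities defining $\mathcal O$.

At $S=-1$ the equations read $z=z_*$, with $(z_*,-1)\in\mathcal O$. So the Brouwer degree is one. By homotopy invariance of the degree on varying open sets, there is a solution $z_r$ in stage (III) for every $r\in(0,\rho]$.

Let $r\to0$ along a sequence for which $z_r$ converges. By \eqref{two}, the same compactness argument applies on each interval $[-1,S]$ with $S<0$. We obtain a solution on $[-1,0)$, with data in $C_c^\infty(\overline{\HH})$, such that
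\begin{equation}\label{last}
c|t|^{l_j+1/8}\le\mu_j(t)\le C|t|^{l_j},\qquad\|\tilde\eps\|_*\lesssim\delta .
\end{equation}
Estimates \eqref{crit} and \eqref{sc} pass to the limit. They show that $\xi_j\to q_j$ and that each $(q_j,0)$ is a simple bubbling point. By Lemma \ref{ereg}, $u$ is bounded away from the $q_j$. Theorem \ref{thm3} and \eqref{last} leave only the possibility $\mu_j=(\beta_j+o(1))\varrho_{l_j}$. Lemma \ref{glob} gives the convergence of the remainder.

It remains to prove the assertion about $Z_0^*$. Take $\delta=\sqrt T$. After rescaling, the points become $q_j/\delta$, and $Z_0^*$ becomes $\delta Z_0^*(\delta x)$. Apply Lemma \ref{data} to each point separately, and add up the resulting functions. Then add $Z_0^*(\delta x)$, cut off so as to vanish on balls of a large fixed radius around the points. If this radius is large and $T$ is small, the additional terms in $\Phi_b$ are as small as we wish near each point, with their derivatives. So the linear correction in the proof of Lemma \ref{data} restores (2) and (3). The radius $\rho$ and the $C^1$ bound on $\varphi_b$ do not depend on $T$. Hence the construction applies for all small $T$.

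In the rescaled variables, $|u|\lesssim\delta$ outside the balls $B_{2\rho}(q_j/\delta)$, by Lemma \ref{ereg} and local existence. The integral of $u^2$ over the boundary part of these balls is $O(\hat\delta)$. Duhamel's formula and the Gaussian decay of $G$ now give
$$|u(x,t)-\delta Z_0^*(\delta x)|\lesssim\delta^2$$
at distance at least $\delta^{-1/2}$ from the points. Scaling back completes the proof. \qed

\end{document}
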